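\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ov}{\overline}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{On Navier-Stokes flows past a rotating obstacle in two dimensions: existence, lift and negative drag}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}
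An obstacle of arbitrary shape rotates with constant angular velocity in a plane viscous stream. For every angular velocity outside a discrete set, with no restriction on its size, we construct time-periodic flows for all sufficiently slow streams, and we prove the Kutta-Joukowski law for their mean force. For slow rotation we obtain a force law that is uniform in both parameters. It shows that the drag changes sign infinitely often as the speed of the stream tends to zero.

\medskip
\noindent{\bf Keywords} Navier-Stokes equations $\cdot$ rotating obstacle $\cdot$ Stokes paradox $\cdot$ Magnus effect

\medskip
\noindent{\bf Mathematics Subject Classification} 35Q30 $\cdot$ 35B10 $\cdot$ 76D05

\section{Introduction}

This paper concerns a rigid obstacle that rotates with angular velocity $\alpha>0$ in a two-dimensional viscous stream of speed $\lambda>0$. We identify $\R^2$ with $\C$, so that $x=re^{i\vartheta}$, $x^\perp=ix$, and the stream has direction $e_1=1$. Write $B_a=\{r<a\}$ and $D_a=\{a<r<2a\}$. Let $K\subset B_1$ be the closure of a nonempty smooth open set, with connected complement. In the time variable $\tau=\alpha t$ the obstacle occupies $K(\tau)=e^{i\tau}K$, and the fluid occupies $\Omega(\tau)=\R^2\setminus K(\tau)$. The equations are
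\begin{equation}\tag{NS$_{\alpha,\lambda}$}\label{NS}
\left\{\begin{aligned}
\alpha\partial_\tau u-\Delta u+u\cdot\nabla u+\nabla p&=0,\quad \dv u=0, && x\in\Omega(\tau),\\
u&=\alpha x^\perp, && x\in\partial\Omega(\tau),\\
u&\to\lambda e_1, && |x|\to\infty .
\end{aligned}\right.
\end{equation}
For $\lambda=0$ the problem is stationary in the frame of the obstacle. For $\lambda>0$ and a general shape it is stationary in no frame, so we take $\tau\in\T=\R/2\pi\mathbb Z$.

We give $\T$ its normalized measure and write $\ov f$ for the mean of $f$ over $\T$, and $f^\sharp=f-\ov f$. The norm of $L^2(\T\times\R^2)$ is $\|\cdot\|$. The spatial Lebesgue and weak Lebesgue norms are $\|\cdot\|_p$ and $\|\cdot\|_{p,\infty}$. We extend $u$ by $\alpha x^\perp$ inside $K(\tau)$. A \emph{periodic flow} is a distributional solution of \eqref{NS} with
\[
\nabla u\in L^2(\T\times\R^2),\qquad u^\sharp\in C(\T;L^2),\qquad u-\lambda e_1\in L^4(\T\times\R^2).
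\]
By interior regularity it tends to $\lambda e_1$ uniformly. Its \emph{mean force} $\cF\in\C$ is defined by
\begin{equation}\label{force}
\cF\cdot\xi=\int_{\R^2}\big(\ov{u\otimes u}-\nabla\ov u\big):\nabla\phi\,dx ,
\end{equation}
where $\phi\in C_0^\infty(\R^2)$ is any solenoidal field equal to the constant $\xi$ in $B_1$. For smooth flows this is the time average of the force of the fluid on the obstacle. The \emph{drag} is $\re\cF$ and the \emph{lift} is $\im\cF$.

Our first result needs no smallness of $\alpha$.

\begin{theorem}\label{thm1}
There is a set $\mathcal A=\mathcal A(K)\subset(0,\infty)$, finite in every bounded interval, with the following property. For each $\alpha\notin\mathcal A$ there are a periodic flow $U$ for $\lambda=0$, with circulation $\Gamma>0$ at infinity, and constants $\lambda_0,\theta,C>0$, such that for $0<\lambda<\lambda_0$ problem \eqref{NS} has a periodic flow $u$ satisfying
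\[
\|\nabla(u-U)\|\le C\lambda,\qquad |\cF+i\Gamma\lambda|\le C\lambda^{1+\theta/2}.
\]
\end{theorem}

To leading order the viscous fluid therefore exerts the inviscid Kutta-Joukowski lift and no drag. For small $\alpha$ we can determine the drag. In that case $U$ is the flow of Higaki, Maekawa and Nakahara \cite{HMN}, and $\Gamma$ is comparable to $\alpha$. Put
\begin{equation}\label{nu}
\mu=\frac{\Gamma}{2\pi},\qquad \nu=(1-i\mu)^{1/2}-1=-\frac{i\mu}{2}+\frac{\mu^2}{8}+O(\mu^3).
\end{equation}

\begin{theorem}\label{thm2}
There are $\alpha_0,C>0$ and $N\in\mathbb N$, depending only on $K$, such that the following holds. Let $0<\lambda\le\alpha\le\alpha_0$ and $L=\log(1/\lambda)$, and assume
\begin{equation}\label{windows}
\Big|L-\frac{2\pi k}{|\im\nu|}\Big|\ge N,\qquad k=1,\dots,N .
\end{equation}
Then \eqref{NS} has a periodic flow whose mean force is continuous in $\lambda$ and satisfies, with $z=\lambda^\nu$,
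\begin{equation}\label{law}
\Big|\cF+\frac{i\Gamma\lambda}{1-z}\Big|\le C\,\frac{\Gamma^2\lambda|z|}{|1-z|^2}.
\end{equation}
In particular,
\begin{equation}\label{drag}
\re\cF=\frac{\Gamma\lambda|z|}{|1-z|^2}\Big(\sin\big(|\im\nu|\,L\big)+O(\alpha)\Big).
\end{equation}
Thus, for every $\alpha\le\alpha_0$, the drag is negative on infinitely many intervals of $\lambda$, and it vanishes along a sequence $\lambda\to0$.
\end{theorem}

\begin{remark}
(i) The shape enters the leading term of \eqref{law} only through $\Gamma$. If $\Gamma L\ll1$, that term is Lamb's drag $4\pi\lambda/L$. If $\Gamma L$ is of order one, it is approximately
\[
\tfrac12\Gamma\lambda\big(\cot(\Gamma L/8\pi)-i\big).
\]
If $\Gamma^2L\gg1$, it is the Kutta-Joukowski force.

(ii) The first interval of negative drag is approximately $4\pi^2/\Gamma<L<8\pi^2/\Gamma$. There the fluid pulls the obstacle upstream. The necessary power is supplied by the torque that maintains the rotation.

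(iii) For a centered disk the flows are stationary, and Theorem \ref{thm1} holds for every $\alpha$ (Remark \ref{disk}). The case $\alpha<0$ follows by reflection.

(iv) The finitely many windows excluded by \eqref{windows} are resonances, in which $|\cF|/\lambda$ would not be small. We do not treat them, nor the range $\lambda>\alpha$. We prove the sign changes only for small $\alpha$, and we make no claim of uniqueness or stability.
\end{remark}

Let us review what is known. Two mechanisms resolve the Stokes paradox in the plane. The first is translation. For $\alpha=0$ and small $\lambda$, stationary flows were constructed by Finn and Smith \cite{FS}, and Korobkov and Ren \cite{KR} proved their uniqueness among flows with finite Dirichlet integral. The drag formula goes back to Lamb \cite{L}. Galdi \cite{G2} treated small time-periodic translations with nonzero mean.

The second mechanism is rotation. It was discovered for the Stokes system by Hishida \cite{H}. The nonlinear problem with $\lambda=0$ and small $\alpha$ was solved in \cite{HMN}; see also Hishida and Kyed \cite{HK}. Fast rotation has been studied for the disk with $\lambda=0$ by Hillairet and Wittwer \cite{HW} and by Gallagher, Higaki and Maekawa \cite{GHM}. The exponent $1+\nu$ already appears in \cite{HW}.

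For bodies that both translate and rotate there is a three-dimensional periodic theory, for instance \cite{EK,G3}. In the plane there are the formal expansions of Glauert \cite{Gl} and Moore \cite{M} for a rapidly rotating disk. We know of no earlier existence theorem for a rotating obstacle of general shape in a plane stream, and of no earlier statement of \eqref{law} or of the sign changes of the drag.

We now explain the idea. In the region $1\ll r\ll1/\lambda$ the mean flow is a small perturbation of the vortex $\mu x^\perp/r^2$. The linearization at this vortex has solutions that are locally almost constant, with velocity $c_0+c_1r^{-\nu}$. The constant part carries the force $-i\Gamma c_0$, and the other part carries no force. The obstacle requires $c_0+c_1\approx0$, while the stream requires $c_0+c_1\lambda^\nu\approx\lambda$. These two conditions give \eqref{law}.

There are two difficulties. (I) The drag may be smaller than the lift by a power of $\lambda$. We resolve it by inserting the slow solution explicitly and measuring the remainder with a weight that first rises and then falls. (II) For large $\alpha$ the linearization at $U$ must be nondegenerate under all periodic perturbations, including those that do not rotate with the obstacle. We prove this for small $\alpha$ and propagate it along a global analytic curve of flows $U$. Besides \cite{HMN}, we use Kondrat'ev's method \cite{Ko}, Hopf's extension, and the continuation theory of Dancer, Buffoni and Toland \cite{BT}.

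Section \ref{s2} treats the linearization at a vortex, and Section \ref{s3} the periodic Oseen system. The flows $U$ are constructed in Section \ref{s4}. Both theorems are proved in Section \ref{s5}.

\section{Preliminaries}\label{s2}

Constants hidden in $\lesssim$ depend only on $K$ unless we say otherwise. We use $\dv(a\otimes b)=b\cdot\nabla a$ for solenoidal $b$, and we write $a\odot b=a\otimes b+b\otimes a$. Fix a smooth radial $\chi$ with $\chi=1$ in $B_1$ and $\chi=0$ outside $B_2$. Put
\[
\chi_a=\chi(\cdot/a),\qquad V_0=x^\perp/r^2,\qquad V=(1-\chi)V_0 .
\]
For a solenoidal field $\phi=\nabla^\perp\psi$, with $\psi$ of mean zero on $D_a$, set $\cC_a\phi=\nabla^\perp(\chi_a\psi)$ and $\cC=\cC_1$. This solenoidal field equals $\phi$ in $B_a$ and vanishes outside $B_{2a}$. The operator $\cC$ is bounded from $H^k(B_2)$ to $H^k(\R^2)$ for $k=0,1$.

If $y$ vanishes on $K(\tau)$, the Poincar\'e and Sobolev inequalities on dyadic annuli give
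\begin{equation}\label{poin}
\|y\|_{L^2(B_2)}+\|(1+r)^{-1/10}y\|_{40}\lesssim\|\nabla y\|_2 .
\end{equation}
Let $\delta_\tau$ be a smooth function of integral one that is supported in $K(\tau)$ and rotates with it. For a bounded force $g$ supported in $B_2$ we can solve $\dv H=g-\delta_\tau\int g$ with $H$ supported in $\ov{B_2}$ and $\|H\|\lesssim\|g\|_\infty$. Thus $g=\dv H$ in $\Omega(\tau)$, and we treat such forces as stresses.

For a complex function $c(r)$ put
\[
M[c]=\nabla^\perp\im\big(c(r)\,re^{-i\vartheta}\big)=c+O(r|c'|).
\]
For any $\mu>0$ define $\nu$ by the square root in \eqref{nu}, so that $\re\nu>0$. The linearized vorticity equation at $\mu V_0$ is $-\Delta\omega+\mu r^{-2}\partial_\vartheta\omega=0$. Since $(1+\nu)^2=1-i\mu$, it is satisfied by the curl of $M[c_0+c_1r^{-\nu}]$. In the next two lemmas $0<\theta<\min(\re\nu,1/4)$, and constants depend on $\mu$ and $\theta$.

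\begin{lemma}\label{mellin}
Let $w\in H^1_{loc}(\R^2)$ be solenoidal and satisfy
\[
-\Delta w+\mu\dv(V\odot w)+\nabla p=\dv G\qquad\text{for }r>2 .
\]
{\rm(i)} For $a\ge4$,
\[
\|r^{\theta-1}w\|_{L^2(4<r<a)}\lesssim\|r^\theta G\|_{L^2(2<r<2a)}+\|w\|_{L^2(D_2)}+a^{\theta-1}\|w\|_{L^2(D_a)} .
\]
{\rm(ii)} Suppose that $\re\nu<1/4$ and $r^{\theta-1}w,\ r^{1/4}G\in L^2(r>2)$. Then there is $c_1\in\C$ such that $w'=w-M[c_1r^{-\nu}]$ satisfies $r^{1/4}\nabla w',\ r^{-3/4}w'\in L^2(r>4)$.
\end{lemma}

\begin{proof}
The operator acting on stream functions is $\mathcal P=\Delta^2-\mu r^{-2}\partial_\vartheta\Delta$. On $r^\sigma e^{in\vartheta}$ the operator $r^4\mathcal P$ acts as multiplication by
\[
(\sigma^2-n^2)\big((\sigma-2)^2-n^2-i\mu n\big).
\]
Since $\re(n^2+i\mu n)^{1/2}\ge|n|$, the only possible zeros with $0<\re\sigma<2$ occur for $n=\pm1$. They are $1$, $1-\nu$ and its conjugate. So the symbol has modulus at least $c(1+|\sigma|+|n|)^4$ on $\re\sigma=1-\theta$. Plancherel's theorem on the cylinder with coordinates $(\log r,\vartheta)$ gives
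\[
\|r^{\theta-1}\Psi\|_{H^2}\lesssim\|r^{\theta+3}\mathcal P\Psi\|_{H^{-2}} .
\]
For (i), apply this to the stream function of $\cC_a(I-\cC_2)w$ that vanishes near the origin. The commutators with the cutoffs have order three, so in $H^{-2}$ they are bounded by the last two terms in (i).

For (ii), use $(I-\cC_2)w$ and move the line of integration from $\re\sigma=1-\theta$ to $\re\sigma=3/4$. The residue is the stream function of $M[c_1r^{-\nu}]$.
\end{proof}

\begin{lemma}\label{liouville}
Let $W\in L^{3,\infty}(\R^2)$ be solenoidal, with $\min(r,1)^\theta\nabla W\in L^2$. If
\[
-\Delta W+\partial_1W+\mu\dv(V_0\odot W)+\nabla p=0\qquad\text{in }\R^2\setminus\{0\},
\]
then $W=0$.
\end{lemma}

\begin{proof}
The vorticity satisfies $-\Delta\omega+\mu r^{-2}\partial_\vartheta\omega=-\partial_1\omega$. Since $p$ is single-valued, the flux of $\nabla\omega-\omega(e_1+\mu V_0)$ through each circle is zero. Interior estimates give $\nabla^k\omega=O(r^{-1-\theta-k})$ at the origin.

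The homogeneous Fourier modes of the left side are $1$, $\log r$, and powers of $r$ whose exponents have real part of modulus larger than $1+\theta$. Solving the ordinary differential equations for the modes gives first $\omega=O(r^{-\theta})$, and then $\omega=c+c'\log r+O(r^{1-\theta})$. The derivatives obey the corresponding bounds. The flux condition forces $c'=0$.

We can now multiply the equation by $\omega\chi_a^2$ and integrate, with no contribution from the origin. As $\omega\in L^2$, letting $a\to\infty$ gives $\nabla\omega=0$, hence $\omega=0$. Thus $W$ is harmonic, its singularity is removable, and $W\in L^{3,\infty}$ forces $W=0$.
\end{proof}

\section{Oseen system with a rotating boundary}\label{s3}

Put $\alpha_*=\min(\alpha,1)$. Throughout this section $0\le\lambda\le\alpha_*$. If $\lambda>0$ we set $R=1/\lambda$ and assume that $R$ is large. A radial weight $\varrho\ge1$ is \emph{admissible} if
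\[
\varrho(0)=1,\qquad\Big|\frac{d\log\varrho}{d\log(1+r)}\Big|\le\frac14,
\]
and if, when $\lambda>0$, it equals a constant $\varrho_\infty\le2R^{1/100}$ for $r\ge R$. The Muckenhoupt $A_2$ constants of $\varrho^2$ are uniformly bounded. For $\lambda=0$ we use only $\varrho=(1+r)^\theta$ with $0<\theta\le1/4$.

Let $\cH$ be the space of periodic solenoidal fields $y$ that vanish on $K(\tau)$ and have $\nabla y\in L^2$ and $y^\sharp\in C(\T;L^2)$. Define the spaces $X$ and $Y$ by the norms
\begin{align*}
\|y\|_{\cH}&=\|\nabla y\|+\alpha_*^{1/2}\sup_\tau\|y^\sharp(\tau)\|_2,\\
\|y\|_X&=\|y\|_\cH+\|\varrho\nabla\ov y\|_2+\varrho_\infty R^{-2/3}\|\ov y-y_\infty\|_{3,\infty},\\
\|H\|_Y&=\|H\|+\|\varrho\ov H\|_2+\varrho_\infty R^{-1/3}\|\ov H\|_{3/2,\infty}.
\end{align*}
Here $y_\infty$ is the limit at infinity of the circular means of $\ov y$. When $\lambda=0$ the weak Lebesgue terms are omitted, and no force $f$ is allowed below.

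\subsection{Linear estimate in the whole plane}

Let $E_\lambda$ be the Oseen tensor of $-\Delta+\lambda\partial_1$, and let $E_0$ be the Stokes tensor.

\begin{lemma}\label{whole}
Let $H\in Y$ be stationary, and let $f$ be stationary, bounded and supported in $B_R$. Then $W=E_\lambda*(\dv H+f)$ satisfies
\[
\|\varrho\nabla W\|_2+\varrho_\infty R^{-2/3}\|W\|_{3,\infty}\lesssim\|H\|_Y+\varrho_\infty R^2\|f\|_\infty .
\]
\end{lemma}

\begin{proof}
For $\lambda=0$ this is the weighted Calder\'on-Zygmund inequality. Otherwise we rescale to $\lambda=1$ and divide $\varrho$ by $\varrho_\infty$. The weight then equals one for $r\ge1$ and lies between $cr^{1/4}$ and $Cr^{-1/4}$ for $r\le1$.

Near the origin $E_1$ has the singularity of $E_0$. For $r\ge1$ and $k\le2$,
\[
|\nabla^kE_1|\lesssim d^{-1-k},\qquad d=r^{1/2}+\operatorname{dist}(x,\R_+e_1);
\]
see \cite[Section VII.3]{G1}. Since $|\{d<t\}|\lesssim t^3$, we have $E_1\in L^{3,\infty}$ and $\nabla E_1\in L^{3/2,\infty}$. The weak Young inequality gives the second estimate.

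For the first, $\nabla^2(\chi E_1)$ is a Calder\'on-Zygmund kernel, so it is bounded in the weighted space. The kernel $\nabla^2((1-\chi)E_1)$ belongs to $L^2\cap L^\infty$. It also acts boundedly on $L^2$, because the symbol of $\nabla^2E_1$ is bounded. It therefore maps $L^1+L^2$, which contains the weighted space, into $L^2\cap L^\infty$, which is contained in it. Finally, $\|\nabla E_1*f\|_{L^2\cap L^\infty}\lesssim\|f\|_\infty$.
\end{proof}

\subsection{Linear estimate in the exterior domain}

We leave the velocity at infinity free and prescribe the momentum flux instead. Consider
\begin{gather}
\alpha\partial_\tau y-\Delta y+\lambda\partial_1y+\nabla p=\dv H+f\qquad\text{in }\Omega(\tau),\label{os}\\
\int(\nabla\ov y+\ov H):\nabla\phi+\lambda\,\partial_1\ov y\cdot\phi\,dx=\int f\cdot\phi\,dx .\label{flux}
\end{gather}
Condition \eqref{flux} is required for all solenoidal $\phi\in C_0^\infty(\R^2)$ that are constant in $B_1$. When $\lambda=0$ it follows from \eqref{os}. Indeed, the left side then depends only on the constant, and a logarithmic cutoff makes $\|\nabla\phi\|_2$ arbitrarily small.

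\begin{lemma}\label{ext}
For $H\in L^2$ and $f=0$, problem \eqref{os}--\eqref{flux} has a unique solution $y=TH\in\cH$. It satisfies
\begin{equation}\label{osc}
\|y\|_\cH\lesssim\|H\|,\qquad \alpha_*\|y^\sharp\|^2\lesssim\|\nabla y\|\big(\|\nabla y\|+\|H\|\big).
\end{equation}
If $\lambda=0$, then $\|\nabla y\|^2=-\int_{\T\times\R^2}H:\nabla y$.

For $H\in Y$ and $f$ as in Lemma \ref{whole}, there is a unique solution $y=T(H,f)\in X$, and
\begin{equation}\label{TX}
\|y\|_X\lesssim\|H\|_Y+\varrho_\infty R^2\|f\|_\infty .
\end{equation}
For fixed $\alpha$, solutions with bounded right side in \eqref{TX} form a precompact set in each $L^2(\T\times B_a)$, even if $\lambda$ varies.
\end{lemma}

\begin{proof}
\emph{Existence.} Add $\epsilon y$ to the left side of \eqref{os}, and impose $y=c\in\C$ on $K(\tau)$. This problem has a unique solution in $C(\T;L^2)\cap L^2(\T;H^1)$. Indeed, a volume-preserving change of variables near the obstacle fixes the domain, and the period map is a contraction.

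Let $g(c)\cdot\xi$ be the left side of \eqref{flux} for $\phi=\cC\xi$, with $\epsilon\int\ov y\cdot\phi$ added. Testing with $y-\cC c$ gives
\begin{equation}\label{en}
\epsilon\|y\|^2+\|\nabla y\|^2+\int H:\nabla y=g(c)\cdot c .
\end{equation}
Taking $H=0$ shows that the linear part of the affine map $g$ is injective. Choose $c$ with $g(c)=0$. Then $\|\nabla y\|$ and $\epsilon^{1/2}\|y\|$ are at most $\|H\|$, and \eqref{poin} applies to $y-c$.

If $\phi\in H^1$ is solenoidal and vanishes in $B_1$, we integrate the equation in $\tau$ and obtain
\[
\alpha\sup_\tau|\langle y^\sharp(\tau),\phi\rangle|\lesssim\big(\|\nabla y\|+\|H\|\big)\|\nabla\phi\|_2+\big(\lambda\|\nabla y\|+\epsilon\|y^\sharp\|\big)\|\phi\|_2 .
\]
Take $\phi=(I-\cC)y^\sharp(\tau)$ and average. For $\epsilon\ll\alpha_*$ this gives the second bound in \eqref{osc}.

Next, $\zeta=y^\sharp+\cC(\ov y-c)$ vanishes on $K(\tau)$ and has the same time derivative as $y$. Testing with $\zeta$ bounds the total variation of $\alpha\|\zeta(\tau)\|_2^2$ by $C\|H\|^2$. This gives the first bound in \eqref{osc}. A weak limit of $y-c$ as $\epsilon\to0$ is a solution, and it is continuous in $\tau$ by the Lions-Magenes lemma.

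\emph{The mean part.} The left side of \eqref{flux}, evaluated on an arbitrary solenoidal $\phi$, equals its value on $\cC(\phi-\phi_{B_2})$, where $\phi_{B_2}$ is the average over $B_2$. It is therefore bounded by $C\|H\|\,\|\nabla\phi\|_{L^2(B_2)}$. Hence there is a stress $\sigma$, supported in $\ov{B_2}$ and with $\|\sigma\|_2\lesssim\|H\|$, such that
\[
\nabla\ov y=\nabla E_\lambda*\dv(\ov H+\sigma).
\]
Lemma \ref{whole} now gives \eqref{TX} for $f=0$.

\emph{Uniqueness.} If $H=0$ and $\lambda>0$, this formula shows that $y-y_\infty\in L^2$. Then \eqref{en} holds with $\epsilon=0$ and $g=0$, so $y=0$. If $\lambda=0$, test \eqref{os} with $y^\sharp+\cC\ov y$ and test \eqref{flux} with $(I-\cC)\ov y$, which is allowed by density. The sum is the stated energy equality, and uniqueness follows.

\emph{The force $f$.} Put $W=E_\lambda*f$ and subtract $(I-\cC)(W-W_{B_2})$. The error is a stress supported in $\ov{B_2}$, of norm at most $C\|\nabla W\|_{L^2(B_2)}$, and the previous case applies.

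\emph{Compactness.} The field $y^\sharp+\cC\ov y$ is bounded in $L^\infty L^2\cap L^2H^1$. Its pairings with solenoidal test fields that rotate with $\Omega(\tau)$ are equicontinuous in $\tau$. The Aubin-Lions argument in the rotating frame, together with Rellich's theorem for $\ov y$, gives the claim.
\end{proof}

To estimate products we introduce
\begin{gather*}
\|w\|_Z=\|\nabla w^\sharp\|+\alpha_*^{1/2}\sup_\tau\|w^\sharp\|_2+\varrho_\infty\Big(R^{-2/3}\|\ov w\|_{3,\infty}+R^{-1/2}\big\|\big(1+\tfrac R{1+r}\big)^{1/8}\ov w\big\|_4\Big),\\
[U']=\sup_\tau\|(1+r)^{1/2}U'(\tau)\|_{40/19}.
\end{gather*}

\begin{lemma}\label{prod}
{\rm(i)} For $\lambda>0$ we have $\|y-y_\infty\|_Z\lesssim\|y\|_X$ and
\[
\|w\otimes w'\|_Y\lesssim R\varrho_\infty^{-1}\|w\|_Z\|w'\|_Z .
\]
{\rm(ii)} We have
\[
\|U'\odot v\|_Y\lesssim\|(1+r)^{2/5}U'\odot v\|\lesssim[U']\,\|(1+r)^{-1/10}v\|_{L^2(\T;L^{40})}.
\]
{\rm(iii)} If $H$ is stationary and supported in $B_R$, then $\|H\|_Y\lesssim\|\varrho H\|_2$. For $a\ge1$,
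\[
\|1_{r>aR}\,V\odot(\ov y-y_\infty)\|_Y\lesssim a^{-1/3}\|y\|_X .
\]
\end{lemma}

\begin{proof}
In $B_R$, both $\varrho/\varrho_\infty$ and its inverse are at most $C(R/(1+r))^{1/4}$. Summing the Poincar\'e-Sobolev inequality over dyadic annuli inward from $r=R$ shows that the normalized $L^4$ mean of $\ov y-y_\infty$ on $D_a$ is at most $C\varrho_\infty^{-1}(R/a)^{1/4}\|y\|_X$. Outside $B_R$ we apply $\|w\|_4\lesssim\|w\|_{3,\infty}^{3/4}\|\nabla w\|_2^{1/4}$ after a cutoff. This proves the first claim in (i).

The bound for $\ov w\otimes\ov{w'}$ is H\"older's inequality. Interpolation and $\alpha_*\ge\lambda$ give
\[
\|w^\sharp\|_{L^4L^4}\lesssim R^{1/4}\|w\|_Z,\qquad\|w^\sharp\|_{L^2L^3}\lesssim R^{1/3}\|w\|_Z .
\]
The mixed products have mean zero, and $\varrho\lesssim R^{1/4}$. So all remaining terms are at most $CR^{3/4}\|w\|_Z\|w'\|_Z$.

Parts (ii) and (iii) follow from H\"older's inequality, with $(1+r)^{-2/5}\in L^6$, $r^{-1/4}\in L^6(B_1)$ and $\|1_{r>a}r^{-1}\|_{3,\infty}\lesssim a^{-1/3}$.
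\end{proof}

\section{Flows without a stream}\label{s4}

In this section $\lambda=0$. A \emph{rotating wave} is a field with $y(\tau,x)=e^{i\tau}y(0,e^{-i\tau}x)$, and we use the same term for tensors. We shall use the following case of \cite[Theorem 4.1]{HMN}, with zero force and $\gamma=1/2$. For small $\alpha$ there is a rotating wave $U$ that solves \eqref{NS} with $\nabla U\in L^2$, and there is $\beta\in\R$, such that
\begin{equation}\label{hmn}
\Big|U-\alpha\chi x^\perp-\frac{\beta}{4\pi}V\Big|\lesssim\kappa(1+r)^{-3/2},\qquad\kappa=\alpha^{1/4}|\log\alpha| .
\end{equation}

\begin{proposition}\label{curve}
There is a continuous curve $(\alpha(s),U(s))$, $s>0$, of rotating waves that are periodic flows for $\lambda=0$, with $\alpha(s)\to0$ as $s\to0$ and $\alpha(s)\to\infty$ as $s\to\infty$. They satisfy
\[
U=\mu V+U',\qquad[U']<\infty,\qquad4\pi\alpha\mu=\|\nabla U\|^2\ge2\alpha^2|K| .
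\]
Near each point the curve has a reparametrization in which $(\alpha,\mu,U')$ is real analytic, with $U'$ measured by $[\,\cdot\,]$. For small $\alpha$, $U$ is the flow in \eqref{hmn}, $\mu\lesssim\alpha$, and $[U']\lesssim\kappa$.
\end{proposition}

\begin{proof}
Let $\cW$ be the space of rotating waves $y\in\cH$ with $(1+r)^{1/2}(|y^\sharp|+|\nabla y^\sharp|)\in L^2$. Let $\mathcal S$ be the space of rotating waves $H\in L^2$ with $(1+r)^{1/2}H^\sharp\in L^2$. In Steps 1--4 constants may depend locally uniformly on $\alpha$.

\emph{Step 1: $T:\mathcal S\to\cW$ is bounded and analytic in $\alpha$.} The symmetry is preserved, by uniqueness. For $k\ne0$ the Fourier coefficients in $\tau$ satisfy $y_k=\mathcal K_k*(\dv H_k+g_k)$. Here $\mathcal K_k$ is the Stokes resolvent kernel with parameter $ik\alpha$. The force $g_k$ is supported in $\ov{B_2}$, and testing with $(I-\cC)\phi$ gives
\[
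\|g_k\|_{H^{-1}}\lesssim|k|\big(\|y_k\|_{H^1(B_2)}+\|H_k\|_2\big).
\]
By Mikhlin's theorem with the $A_2$ weight $1+r$, the operator $\mathcal K_k*\dv$ maps weighted $L^2$ to weighted $H^1$ uniformly in $k$. Also $|\nabla^j\mathcal K_k|\lesssim|k|^{-1}r^{-2-j}$ for $r\ge1$. Boundedness follows. If $y=T_\alpha H$, multiplying \eqref{os} by $\alpha'/\alpha$ gives
\begin{equation}\label{res}
y=T_{\alpha'}\big(H+(\alpha'/\alpha-1)(H+\nabla y)\big).
\end{equation}
A Neumann series shows analyticity. The same argument applies to $T:Y\to X$.

\emph{Step 2: the equation.} Put $U=\alpha h+y$ with $h=\chi x^\perp$. The mean of a solenoidal rotating wave has the form $\ov U=g(r)x^\perp$. Hence $\|\ov U\|_\infty\lesssim\|\nabla U\|$, $\ov U\to0$ at infinity, and $\dv(\ov U\otimes\ov U)$ is a gradient. So we must solve
\begin{equation}\label{fix}
y=T\big(\alpha\nabla h-\cN(U)\big),\qquad\cN(U)=\ov U\odot U^\sharp+U^\sharp\otimes U^\sharp .
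\end{equation}
This equation is analytic on $(0,\infty)\times\cW$. The derivative $\cN'(U):\cW\to\mathcal S$ is compact, by Rellich's theorem and the decay of the fixed factor. So the linearization is Fredholm of index zero.

\emph{Step 3: a priori bounds.} Let $m(r)$ be the mean of $U_r^\sharp U_\vartheta^\sharp$. For $r>1$ the mean equation says that $r^3g'-r^2m$ is a constant, which we call $-2\mu$. Thus
\begin{equation}\label{swirl}
\ov U=\mu V_0-x^\perp\int_r^\infty m(t)\,\frac{dt}{t}\qquad(r>1).
\end{equation}
The energy equality of Lemma \ref{ext} and the identity $\int\cN(U):\nabla U=0$ give
\begin{equation}\label{torque}
\|\nabla U\|^2=\alpha\int\big(\nabla U-\cN(U)\big):\nabla h=2\pi\alpha\int_1^2(r^3g'-r^2m)\chi'\,dr=4\pi\alpha\mu .
\end{equation}
By \eqref{poin}, the first equality gives $\|\nabla U\|\lesssim\alpha$ when $\alpha$ is small. For general $\alpha$, test instead with $U-\alpha h_\epsilon$, where $h_\epsilon$ is Hopf's solenoidal extension of $x^\perp$ \cite[Section IX.4]{G1}, rotating with the obstacle. It satisfies $|\int(y\otimes y):\nabla h_\epsilon|\le\epsilon\|\nabla y\|^2$ for $y$ vanishing on $K(\tau)$, and this bounds $\|\nabla U\|$.

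Since $\|\cN(U)\|\lesssim\|\nabla U\|\,\|U^\sharp\|$, the second estimate in \eqref{osc} bounds $\|U^\sharp\|$. For small $\alpha$ it gives $\|U^\sharp\|\lesssim\alpha^{1/2}$, with a constant independent of $\alpha$. By \eqref{swirl}, $|\ov U|\lesssim(1+r)^{-1}$.

\emph{Step 4: compactness.} Take solutions $U_n$ with $\alpha_n$ in a compact interval, and take $|x_n|\to\infty$. In the rotating frame, $x^\perp\cdot\nabla\curl U_n^\sharp$ is bounded in $H^{-2}$ on far unit disks. Dividing by $|x_n|$, we see that any weak $H^1$ limit of $U_n^\sharp(0,x_n+\cdot)$ has a curl that is constant in one direction. The limit is therefore zero. So the $L^4$ norms of $U^\sharp$ on far unit disks tend to zero uniformly. For each $\epsilon>0$ it follows that
\[
\|\cN(U)\|_{\mathcal S}\le\epsilon\|y\|_\cW+C_\epsilon ,
\]
and solutions are bounded in $\cW$. The tails of $\cN(U)$ then decay uniformly in $\mathcal S$, so \eqref{fix} shows that the solution set is compact.

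\emph{Step 5: small $\alpha$.} The flow \eqref{hmn} solves \eqref{fix}, and it lies in $\cW$ by Step 1. For any solution, Step 3 and Ladyzhenskaya's inequality give $\|\cN'(U)\eta\|\lesssim\alpha^{1/2}\|\eta\|_\cH$. Hence for small $\alpha$ the solution is unique and its linearization is invertible.

Theorem A.1 in the Appendix now provides the curve. The integral term in \eqref{swirl} is $O(r^{-2})$ and is quadratic in $(1+r)^{1/2}U^\sharp$. Together with \eqref{torque}, this gives the finiteness and analyticity of $U'$. It also gives $\beta=4\pi\mu$ in \eqref{hmn}, whence $[U']\lesssim\kappa$ for small $\alpha$.
\end{proof}

\section{Solvability of the nonlinear problem}\label{s5}

Let $U=\mu V+U'$ be as above, and put $\Gamma=2\pi\mu$. Write $u=U+v$ and $w=v-\lambda e_1$. Then $v$ must vanish on $K(\tau)$ and satisfy
\begin{equation}\label{veq}
\alpha\partial_\tau v-\Delta v+\lambda\partial_1v+\dv(U\odot v)+\nabla p=-\dv(w\otimes w).
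\end{equation}

\begin{lemma}\label{forcelem}
Suppose that $v$ solves \eqref{veq}, that $2\le a\le R$, and that $\ov v=M[c_0+c_1r^{-\nu}]+q$ in $D_a$. Assume that
\[
\|w\|_Z+\|(1+r)^{2/5}U'\odot v\|+\big\|\varrho\,(|\nabla q|+|q|/r)\big\|_{L^2(D_a)}\lesssim\lambda .
\]
Then
\[
|\cF+i\Gamma c_0|\lesssim(1+\mu)\,\lambda\big(\varrho(a)^{-1}+(a/R)^{1/2}\big).
\]
\end{lemma}

\begin{proof}
Take $\phi=\cC_a\xi$ in \eqref{force}. Then $\nabla\phi$ is supported in $\ov{D_a}$, and $\|\nabla\phi\|_2\lesssim|\xi|$. The mean force of $U$ is invariant under rotations, so it is zero.

The field $M[c_1r^{-\nu}]$ solves the linearized equation. Its contribution is therefore independent of $a$. It is also $O(a^{-\re\nu})$, so it vanishes.

For the constant $c_0$ we use $c_0\cdot\nabla\phi=\nabla(c_0\cdot\phi)+c_0^\perp\curl\phi$ and the Biot-Savart formula:
\[
\mu\int(V_0\odot c_0):\nabla\phi=\mu\,c_0^\perp\cdot\int V_0\curl\phi=-\Gamma\,c_0^\perp\cdot\xi .
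\]
The terms with $q$, $U'\odot v$ and $w\otimes w$ are $O((1+\mu)\lambda/\varrho(a))$, by Lemma \ref{prod}. Finally, $\lambda^2e_1\otimes e_1$ contributes nothing, and
\[
\|\lambda e_1\odot\ov w\|_{L^2(D_a)}\lesssim\lambda a^{1/2}\|\ov w\|_4\lesssim\lambda(a/R)^{1/2}.\qedhere
\]
\end{proof}

\subsection{Slow rotation}

\begin{proof}[Proof of Theorem \ref{thm2}]
Put
\[
\ell(r)=\frac{1-r^{-\nu}}{\nu},\qquad\varepsilon=\frac1{|\ell(R)|}=\frac{|\nu|}{|1-z|}.
\]
For small $\alpha$ we have $|z|\ge R^{-1/100}$, $\varepsilon\gtrsim\mu$ and $\varepsilon\ge1/L$. We construct the flow under the assumption $\varepsilon\le\varepsilon_0$, where $\varepsilon_0$ depends only on $K$.

This assumption follows from \eqref{windows}. Indeed, if $\varepsilon>\varepsilon_0$, then $|\nu L+2\pi ik|\lesssim\mu/\varepsilon_0$ for some integer $k\ge0$. The real part gives $\mu L\lesssim1/\varepsilon_0$, so $k\lesssim1/\varepsilon_0$. The imaginary part gives $|L-2\pi k/|\im\nu||\lesssim1/\varepsilon_0$. The case $k=0$ is excluded because $L\ge\log(1/\alpha_0)$.

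\emph{Step 1: the ansatz.} Use the admissible weight
\[
\varrho=\min\Big\{(1+r)^{1/4},\ |z|^{-1}\Big(\frac{1+R}{1+r}\Big)^{1/4}\Big\}\quad(r\le R),\qquad\varrho_\infty=|z|^{-1}.
\]
Its maximum is at a radius comparable to $a=|z|^{-2}R^{1/2}\in[R^{1/2},R^{0.52}]$. For $y\in X$ let $b$ be the average of $\ov y$ over $D_a$. Summing Poincar\'e's inequality inward and outward from $D_a$ gives
\begin{equation}\label{hardy}
|b|+|z|^{-1}|b-y_\infty|+\Big\|\frac{\varrho\,(\ov y-b)}{1+r}\Big\|_{L^2(B_R)}\lesssim\|y\|_X .
\end{equation}
With $\eta=\chi_{R/2}$, set
\begin{gather*}
F=\frac{\lambda-y_\infty}{\ell(R)},\qquad S=M\big[F(1-\chi)\big(\eta\ell+(1-\eta)\ell(R)\big)\big],\\
P=M\big[\eta b+(1-\eta)y_\infty\big],\qquad v=y+S .
\end{gather*}
Then $v$ vanishes on $K(\tau)$, and $w=(y-y_\infty)+(S-F\ell(R))$. Equation \eqref{veq} becomes
\[
\alpha\partial_\tau y-\Delta y+\lambda\partial_1y+\nabla p=-g-\dv H,
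\]
where
\begin{align*}
g&=-\Delta S+\mu\dv\big(V\odot(S+P)\big),\\
H&=\lambda\big(S-F\ell(R)\big)\otimes e_1+U'\odot v+\mu V\odot(y-P)+w\otimes w .
\end{align*}

\emph{Step 2: estimates.} Put $m=\|y\|_X+|F|$. Since $\ell(r)-\ell(R)=z\,\ell(r/R)$, we have
\[
|S|\lesssim|F|\log(2+r),\qquad|S-F\ell(R)|\lesssim|Fz|\Big(\frac R{1+r}\Big)^{1/4}1_{r<R}.
\]
So the first term of $H$ has $Y$ norm $O(|F|)$, and $\|w\|_Z\lesssim m$. The second term is $O(\kappa m)$, by Lemma \ref{prod}(ii) and \eqref{poin}. The mean of the third is $O(\mu m)$, by \eqref{hardy} and Lemma \ref{prod}(iii). Its oscillating part is $O(\mu\alpha^{-1/2}m)$. With Lemma \ref{prod}(i) we obtain
\[
\|H\|_Y\lesssim|F|+\kappa m+Rm^2 .
\]

For $2<r<R/2$ we have $S+P=M[b+F\ell]$, and for $r>R$ we have $S+P=\lambda e_1$. Hence $\curl g$ is supported in $\ov{D_1}\cup\ov{D_{R/2}}$, with
\[
|\curl g|\lesssim|F|+\mu|b|\ \text{ in }D_1,\qquad|\curl g|\lesssim R^{-3}\big(|Fz|+\mu|b-y_\infty|\big)\ \text{ in }D_{R/2}.
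\]
Moreover, $\curl g$ contains only the angular modes $\pm1$. By changing the pressure, we may therefore replace $g$ by the radial field $g_r\,x/r$ with $\partial_\vartheta g_r=-r\curl g$ and zero angular mean. Its part in $D_1$ is treated as a stress, and its part in $D_{R/2}$ as the force $f$ of Lemma \ref{ext}. By \eqref{hardy}, both contribute $O(|F|+\mu m)$ to \eqref{TX}.

\emph{Step 3: the fixed point.} Applying $T$ to these data defines a map $\Phi$ on $X$ with
\[
\|\Phi(y)\|_X\lesssim|F|+\kappa m+Rm^2,\qquad|F|\le\varepsilon\big(\lambda+C\|y\|_X\big).
\]
Every term is linear or quadratic in $(y,F)$. So, for a suitable $C_1$, the map $\Phi$ preserves the ball $\|y\|_X\le C_1\varepsilon\lambda$ and has Lipschitz constant $O(\varepsilon+\kappa)$ there. For small $\varepsilon_0$ and $\alpha_0$ it has a unique fixed point in this ball, which gives a periodic flow.

If $\lambda_n\to\lambda>0$, the fixed points converge along a subsequence, weakly and locally strongly, by Lemma \ref{ext}. The limit is a fixed point in the ball for $\lambda$. By uniqueness and \eqref{force}, the mean force is continuous in $\lambda$.

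\emph{Step 4: the force.} In $D_a$ we have $\ov v=M[b+F\ell]+(\ov y-b)$. Lemma \ref{forcelem} applies with
\[
c_0=b+\frac F\nu=\lambda+\frac{Fz}\nu+(b-y_\infty),
\]
and its error is $O(\lambda^{9/8})$. We also have
\[
F=\frac{\lambda}{\ell(R)}\big(1+O(\varepsilon)\big),\qquad|b-y_\infty|\lesssim\varepsilon\lambda|z|,\qquad\Big|\frac\Gamma\nu\Big|\lesssim1 .
\]
Therefore
\[
\cF=-i\Gamma\lambda\Big(1+\frac z{1-z}\Big)+O\big(\varepsilon^2\lambda|z|+\mu\varepsilon\lambda|z|+\lambda^{9/8}\big).
\]
Since $\mu\lesssim\varepsilon$ and $\lambda^{1/8}\lesssim L^{-2}R^{-1/100}\le\varepsilon^2|z|$, this is \eqref{law}. Taking real parts and using $\im z=|z|\sin(|\im\nu|L)$ gives \eqref{drag}. Condition \eqref{windows} holds for all large $L$, so the last assertion follows from the intermediate value theorem.
\end{proof}

\subsection{Rotation of arbitrary size}

Let $0<\theta<\min(\re\nu,1/100)$. We use $\varrho=(1+\min(r,R))^\theta$, with $R=\infty$ when $\lambda=0$. From now on constants may depend on $U$ and $\theta$, except in the proof of Lemma \ref{small}. Put
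\[
\mathcal L_\lambda w=\alpha\partial_\tau w-\Delta w+\lambda\partial_1w+\dv(U\odot w).
\]
We call $(U,\theta)$ \emph{nondegenerate} if, for $\lambda=0$, the only $w\in X$ with $w_\infty=0$ and $\mathcal L_0w+\nabla p=0$ in $\Omega(\tau)$ is $w=0$.

If $w_\infty=0$, Hardy's inequality and Lemma \ref{prod} give
\begin{equation}\label{hardy2}
\|(1+r)^{\theta-1}\ov w\|_{L^2(B_R)}+\|U\odot w\|_Y\lesssim\|w\|_X .
\end{equation}
We also use the seminorm
\[
\mathfrak n(w)=\|(1+r)^{2/5}U'\odot w\|+\|V\odot w^\sharp\|+\|w\|_{L^2(\T\times B_4)} .
\]
If $w_n$ is bounded in $\cH$ and tends to zero in every $L^2(\T\times B_a)$, then $\mathfrak n(w_n)\to0$. Indeed, $U'$ and $V$ have small tails, and $w_n\to0$ in $L^2(\T;L^{40}(B_a))$ by interpolation.

\begin{lemma}\label{small}
For small $\alpha$, $(U,\theta)$ is nondegenerate for every $\theta$ as above.
\end{lemma}

\begin{proof}
Let $w$ be in the kernel. Apply Lemma \ref{mellin}(ii) to $\ov w$, with the stress $-\ov{U'\odot w}$. It gives $w=y+S$, where $S=M[F(1-\chi)\ell]$ for some $F\in\C$, the field $y$ belongs to $X$ for the weight $(1+r)^{1/4}$, and $y_\infty=-F/\nu$. Moreover,
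\[
\alpha\partial_\tau y-\Delta y+\nabla p=-g-\dv\big(U'\odot w+\mu V\odot(y-y_\infty)\big),
\]
where $g=-\Delta S+\mu\dv(V\odot(S+y_\infty))$.

As in Step 2 above, $g$ is equivalent to a force in $B_2$ of size $O(|F|+\mu|y_\infty|)$. Lemma \ref{ext} gives
\[
\|y\|_X\lesssim|F|+\kappa\big(\|y\|_X+|F|\big),
\]
with a constant depending only on $K$. Hence $|F/\nu|=|y_\infty|\lesssim\|y\|_X\lesssim|F|$. Since $\nu$ is small, $F=0$ and $y=0$.
\end{proof}

\begin{lemma}\label{generic}
For all $s$ outside a set that is finite in every bounded interval, there is $\theta$ such that $(U(s),\theta)$ is nondegenerate.
\end{lemma}

\begin{proof}
Fix $s_1$ in the range of Lemma \ref{small}, fix $s_2>s_1$, and choose one $\theta$ that is allowed on all of $[s_1,s_2]$. For $\lambda=0$ the space $Y$ is, up to an equivalent norm, a real Hilbert space. Define $\mathcal B(s):Y\to Y\times\C$ by
\[
\mathcal B(s)G=(G+U\odot w,\ y_\infty),\qquad y=TG,\quad w=y-(I-\cC)y_\infty .
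\]
This operator is injective exactly when $(U(s),\theta)$ is nondegenerate.

Let $H$ be the first component of $\mathcal B(s)G$. Then $\ov w$ satisfies the equation of Lemma \ref{mellin} with the stress $\ov H-\ov{U'\odot w}$. Letting $a\to\infty$ in part (i) of that lemma bounds $V\odot\ov w$, and we get
\[
\|G\|_Y\lesssim\|H\|_Y+\mathfrak n(w).
\]
By Lemma \ref{ext} the last term is a compact seminorm of $G$. So $\mathcal B(s)$ has closed range and finite-dimensional kernel, and $\mathcal B(s)^*\mathcal B(s)$ is Fredholm of index zero.

By Proposition \ref{curve} and \eqref{res}, this family is analytic near each point after reparametrization. It is invertible at $s_1$. The analytic Fredholm theorem, applied successively on overlapping intervals, shows that it is invertible at all but finitely many points of $[s_1,s_2]$. Since $s_2$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}\label{inverse}
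Let $(U,\theta)$ be nondegenerate. For all small $\lambda>0$ there is a linear map $Y\ni H\mapsto w\in X$ such that
\[
\mathcal L_\lambda w+\nabla p=\dv H\ \text{ in }\Omega(\tau),\qquad w_\infty=0,\qquad\|w\|_X\le C\|H\|_Y,
\]
with $C$ independent of $\lambda$.
\end{lemma}

\begin{proof}
\emph{Step 1: a Fredholm problem.} For $F\in\C$ let $f_F=c\lambda^2\chi_{R/2}F$, with $c$ chosen so that $\int f_F=F$. There is $H_F$, linear in $F$ and supported in $\ov{B_R}$, with
\[
\dv H_F=F\delta_\tau-f_F,\qquad|H_F|\lesssim|F|/(1+r).
\]
Then $\Lambda_F=T(H_F,f_F)$ solves the homogeneous equation \eqref{os}, and $\|\Lambda_F\|_X\lesssim R^\theta|F|$. Consider the map
\[
(G,F)\mapsto(G+U\odot w,\ y_\infty),\qquad y=TG+\Lambda_F,\quad w=y-(I-\cC)y_\infty ,
\]
on $Y\times\C$. For fixed $\lambda$ it is a compact perturbation of the identity, by Lemmas \ref{ext} and \ref{prod}. A preimage of $(H,0)$ gives the required $w$.

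For such a preimage, \eqref{flux} gives
\begin{equation}\label{F}
F\cdot\xi=\int(\nabla\ov w+\ov G):\nabla\phi+\lambda\,\partial_1\ov w\cdot\phi\,dx,\qquad\phi=\cC_R\xi .
\end{equation}
It suffices to prove $\|w\|_X\le C\|H\|_Y$ for every such preimage. Indeed, $H=0$ then gives $w=0$, $G=0$ and $F=0$, so the map is bijective.

\emph{Step 2: an estimate with lower order terms.} Integration by parts in \eqref{F} yields
\[
R^\theta|F|\lesssim\|G\|_Y+R^{\theta-1}\|\ov w\|_{L^2(D_R)} .
\]
In $G=H-U\odot w$, the only term not controlled by $H$ and $\mathfrak n(w)$ is $\mu V\odot\ov w$. Fix a large number $a$. For $r>aR$ we use Lemma \ref{prod}(iii). For $4<r<R/a$ we use Lemma \ref{mellin}(i), with the stress
\[
\ov H-\ov{U'\odot w}-\lambda\ov w\otimes e_1 .
\]
There $\lambda r\le2/a$, so by \eqref{hardy2} the last part of this stress contributes $O(a^{-1}\|w\|_X)$. Altogether,
\begin{equation}\label{apriori}
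\|w\|_X\le C\big(\|H\|_Y+\mathfrak n(w)+a^{-1/3}\|w\|_X\big)+C_aR^{\theta-1}\|\ov w\|_{L^2(R/a<r<aR)} .
\end{equation}
We fix $a$ so that the term with $a^{-1/3}$ is absorbed.

\emph{Step 3: removal of the lower order terms.} Suppose that the bound fails. Then there are $\lambda_n\to0$ and solutions with $\|w_n\|_X=1$ and $\|H_n\|_Y\to0$. By Step 2 and \eqref{hardy2}, $\|G_n\|_Y+R_n^\theta|F_n|$ is bounded. By Lemma \ref{ext}, a subsequence of $w_n$ converges in every $L^2(\T\times B_{a'})$. The limit belongs to the space $X$ for $\lambda=0$, has $w_\infty=0$ by \eqref{hardy2}, and solves $\mathcal L_0w+\nabla p=0$. By nondegeneracy it is zero. Hence $\mathfrak n(w_n)\to0$.

Next put $W_n(x)=R_n^\theta\,\ov{w_n}(R_nx)$. These fields are bounded in $L^{3,\infty}$, and $\min(r,1)^\theta\nabla W_n$ is bounded in $L^2$. The rescaled stresses arising from $H_n$ and $U'\odot w_n$ tend to zero in $L^2_{loc}(\R^2\setminus\{0\})$. Any limit of $W_n$ therefore satisfies the hypotheses of Lemma \ref{liouville}, and it is zero. By Rellich's theorem the last term in \eqref{apriori} tends to zero. This contradicts $\|w_n\|_X=1$.
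\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\mathcal A$ consist of the values $\alpha(s)$ at the exceptional $s$ of Lemma \ref{generic}. Since $\alpha(s)\to\infty$, this set is finite in every bounded interval. Every $\alpha\notin\mathcal A$ is attained on the curve, and so it has a nondegenerate pair $(U,\theta)$.

Put $k=(I-\cC)e_1$ and $v=\lambda k+y$, with $y_\infty=0$. Then $w=y-\lambda\cC e_1$, and \eqref{veq} reads
\[
\mathcal L_\lambda y+\nabla p=-\lambda\mathcal L_\lambda k-\dv(w\otimes w).
\]
For $r>2$ we have $\dv(V\odot k)=\partial_1V=\nabla V_1$. So, modulo a gradient, $\mathcal L_\lambda k$ is the sum of a bounded force in $B_2$ and $\dv(U'\odot k)$. It is thus the divergence of a stress bounded in $Y$. By Lemma \ref{prod},
\[
\|w\otimes w\|_Y\lesssim R^{1-\theta}\big(\lambda+\|y\|_X\big)^2 .
\]
With Lemma \ref{inverse}, the equation becomes a fixed point problem on a ball $\|y\|_X\le C\lambda$, with Lipschitz constant $O(\lambda^\theta)$. For small $\lambda$ we obtain a periodic flow with $\|\nabla(u-U)\|\lesssim\lambda$.

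Finally, apply Lemma \ref{forcelem} with $a=R^{1/2}$, $c_0=\lambda$, $c_1=0$ and $q=\ov y$. Its hypotheses hold by \eqref{hardy2}, and it gives $|\cF+i\Gamma\lambda|\lesssim\lambda^{1+\theta/2}$.
\end{proof}

\begin{remark}\label{disk}
Let $K$ be a centered disk of radius $r_0$, so that $U=\alpha r_0^2V_0$ in the fluid. If $\delta_\tau$ is chosen radial, the proofs can be restricted to stationary fields, and nondegeneracy is needed only for those. It then holds for every $\alpha$. For $n\neq0$, the $n$-th mode of a stream function in the kernel is $cr^{-|n|}+c'r^{2-\zeta_n}$, where $\zeta_n=(n^2+i\mu n)^{1/2}$ is not real. The no-slip condition forces $c=c'=0$. The mode $n=0$ is $c+c'\log r$, and $c'=0$.
\end{remark}

\section*{Appendix}

The following form of the analytic continuation theorem was used in Section \ref{s4}.

\medskip
\noindent{\bf Theorem A.1.} {\it Let $\cW$ be a Banach space and let $\mathcal G:(0,\infty)\times\cW\to\cW$ be real analytic. Assume that:
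\begin{itemize}
\item[\rm(a)] $\partial_y\mathcal G$ is Fredholm of index zero at every zero of $\mathcal G$;
\item[\rm(b)] the zeros with $\alpha$ in a compact interval form a compact set;
\item[\rm(c)] for every small $\alpha$ there is exactly one zero, $\partial_y\mathcal G$ is invertible there, and this zero tends to $0$ with $\alpha$.
\end{itemize}
Then these zeros extend to a continuous curve of zeros $(\alpha(s),y(s))$, $s>0$, with $\alpha(s)\to\infty$ as $s\to\infty$. Near each point the curve has a real analytic reparametrization.}

\medskip
This is \cite[Theorem 9.1.1]{BT}, in the version for curves that start at the boundary of the parameter range \cite[Theorem 6.1]{CWW}. Of the alternatives listed there, (b) excludes loss of compactness and blowup at a finite positive $\alpha$, and (c) excludes a return to small $\alpha$. In our application the convergence in (c) follows from \eqref{hmn}, the bound $\|\nabla U\|\lesssim\alpha$, and a local energy estimate on the annuli $D_a$ with $\chi_a$ radial. It is used only to label the starting point: the continuation itself begins at one fixed small $\alpha$.

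\begin{thebibliography}{99}
\bibitem{BT} B. Buffoni, J. Toland, \emph{Analytic Theory of Global Bifurcation}, Princeton University Press, 2003.
\bibitem{CWW} R. M. Chen, S. Walsh, M. H. Wheeler, Existence and qualitative theory for stratified solitary water waves, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018).
\bibitem{EK} T. Eiter, M. Kyed, Viscous flow around a rigid body performing a time-periodic motion, arXiv:1912.04938.
\bibitem{FS} R. Finn, D. R. Smith, On the stationary solutions of the Navier-Stokes equations in two dimensions, Arch. Ration. Mech. Anal. 25 (1967).
\bibitem{G1} G. P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier-Stokes Equations. Steady-State Problems}, 2nd ed., Springer, 2011.
\bibitem{G2} G. P. Galdi, On time-periodic flow of a viscous liquid past a moving cylinder, Arch. Ration. Mech. Anal. 210 (2013).
\bibitem{G3} G. P. Galdi, Navier-Stokes flow past a rigid body that moves by time-periodic motion, arXiv:2104.14024.
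\bibitem{GHM} I. Gallagher, M. Higaki, Y. Maekawa, On stationary two-dimensional flows around a fast rotating disk, arXiv:1710.01029.
\bibitem{Gl} M. B. Glauert, The flow past a rapidly rotating circular cylinder, Proc. Roy. Soc. London A 242 (1957).
\bibitem{HMN} M. Higaki, Y. Maekawa, Y. Nakahara, On stationary Navier-Stokes flows around a rotating obstacle in two-dimensions, Arch. Ration. Mech. Anal. 228 (2018); arXiv:1701.01215.
\bibitem{HW} M. Hillairet, P. Wittwer, On the existence of solutions to the planar exterior Navier Stokes system, J. Differential Equations 255 (2013).
\bibitem{H} T. Hishida, Asymptotic structure of steady Stokes flow around a rotating obstacle in two dimensions, arXiv:1503.02321.
\bibitem{HK} T. Hishida, M. Kyed, On the asymptotic structure of steady Stokes and Navier-Stokes flows around a rotating two-dimensional body, Pacific J. Math. (2020).
\bibitem{Ko} V. A. Kondrat'ev, Boundary value problems for elliptic equations in domains with conical or angular points, Trudy Moskov. Mat. Obshch. 16 (1967).
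\bibitem{KR} M. Korobkov, X. Ren, Uniqueness of plane stationary Navier-Stokes flow past an obstacle, Arch. Ration. Mech. Anal. 240 (2021).
\bibitem{L} H. Lamb, On the uniform motion of a sphere through a viscous fluid, Phil. Mag. 21 (1911).
\bibitem{M} D. W. Moore, The flow past a rapidly rotating circular cylinder in a uniform stream, J. Fluid Mech. 2 (1957).
\end{thebibliography}

\end{document}
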